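# Spectral invariance and $H_\infty$-calculus for every Hörmander metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weyl–Hörmander algebra $S(1,g)$ is spectrally invariant in $\mathcal L(L^2)$ for every Hörmander metric $g$. This was known only under additional hypotheses such as geodesic temperance. We deduce that, for an operator of the calculus with its natural Sobolev domain, invertibility and sectoriality on $L^2$ imply a bounded $H_\infty$-calculus with values in $S(1,g)$. We also construct Hörmander metrics that are not geodesically temperate. For these metrics the characterization by iterated commutators and the $C^\infty$ functional calculus both fail, although a Gevrey functional calculus always holds.

## 1. Introduction

Let $W=\mathbb R^{2n}$, with symplectic form $\sigma$. For a positive definite quadratic form $q$ put $q^\sigma(T)=\sup_{S\ne0}\sigma(T,S)^2/q(S)$. A *Hörmander metric* is a measurable family $(g_X)_{X\in W}$ of such forms with $g_X\le g_X^\sigma$ and
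$$g_X(X-Y)\le C_0^{-1}\ \Longrightarrow\ (g_X/g_Y)^{\pm1}\le C_0,\qquad (g_X/g_Y)^{\pm1}\le C_0\big(1+g^\sigma_X(X-Y)\big)^{N_0}.\tag{1}$$
These two conditions are called slow variation and temperance. A *weight* is a positive function $m$ satisfying (1) with $m(X)/m(Y)$ in place of $g_X/g_Y$. The numbers $C_0,N_0$ are the *structure constants*. The Planck function is $h(X)=\sup_T(g_X(T)/g^\sigma_X(T))^{1/2}$.

The class $S(m,g)$ is defined by the seminorms
$$\|a\|_{l;m,g}=\max_{q\le l}\ \sup_{X,T_i}\ \frac{|\partial_{T_1}\cdots\partial_{T_q}a(X)|}{m(X)\prod_i g_X(T_i)^{1/2}}.$$
We write $\|a\|_l$ when $m=1$. Symbols may take values in square matrices of a fixed size. We denote the Weyl quantization by $a^w$, and define $\#$ by $a^wb^w=(a\#b)^w$. The Sobolev space $H(m)$ consists of the $u\in\mathcal S'$ with $b^wu\in L^2$ for all $b\in S(m,g)$. Operator norms without a subscript are taken on $L^2$.

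### What was known

The calculus is *spectrally invariant* if the inverse of every $L^2$-invertible operator with symbol in $S(1,g)$ again has its symbol in $S(1,g)$. Beals [2] proved this for the Beals–Fefferman classes.

The most general previous result is due to Bony and Chemin [7, Theorem 7.6]; see also Lerner [12, Theorem 2.6.27]. It requires *geodesic temperance*:
$$(g_X/g_Y)^{\pm1}\le C(1+d(X,Y))^N.$$
Depending on the author, $d$ is the geodesic distance of $g^\sigma$ or of the geometric mean of $g$ and $g^\sigma$. The versions agree when $g=g^\sigma$. Under geodesic temperance, Bony [5, 6] characterized the operators of the calculus by iterated commutators and obtained a smooth functional calculus. The hypothesis remains in later work, such as [13].

Bilyj, Schrohe and Seiler [4] used spectral invariance to construct an $H_\infty$-calculus for hypoelliptic operators. In the Weyl–Hörmander setting they assume geodesic temperance, reinforced slowness, scalar symbols, and $h^L\lesssim m\lesssim h^{-L}$. About $S(1,g)$ they write: "It is not clear whether this algebra is always spectrally invariant." To my knowledge this question has remained open, as has the question whether geodesic temperance can fail.

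### Results

In Theorems A, B and C, the metric $g$ is an **arbitrary** Hörmander metric. The exponent $\omega\in(0,1)$ depends only on $n,C_0,N_0$.

**Theorem A (spectral invariance).**

1. If $a\in S(1,g)$ and $a^w$ is invertible on $L^2$, then $(a^w)^{-1}=b^w$ with $b\in S(1,g)$. For each $l$ there are $l',C$ such that, for $R\ge1$,
$$\|a\|_{l'}\le R,\quad\|(a^w)^{-1}\|\le R\quad\Longrightarrow\quad\|b\|_l\le\exp\big(CR^{4\omega/(1-\omega)}\big).$$
2. If $a\in S(m,g)$ and $a^w:H(mm_1)\to H(m_1)$ is bijective for one weight $m_1$, then $a$ has a two-sided $\#$-inverse in $S(1/m,g)$.

Theorem A follows from an estimate for powers.

**Theorem B (powers).** For each $l$ there are $l',C$ such that every $a\in S(1,g)$ with $\|a^w\|\le1$ satisfies
$$\|a^{\#k}\|_l\le\big(2+\|a\|_{l'}\big)^{Ck^\omega},\qquad k\ge1.\tag{2}$$
Consequently, if $A\in\operatorname{Op}S(1,g)$ is self-adjoint and $f$ is Gevrey of order $s\in(1,1/\omega)$, then $f(A)\in\operatorname{Op}S(1,g)$.

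For $0<\theta<\pi$ let $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$ and $\Lambda_\theta=\mathbb C\setminus\Sigma_\theta$.

**Theorem C ($H_\infty$-calculus).** Let $m\ge1$ be a weight, let $a\in S(m,g)$, and let $A=a^w$ act in $L^2$ with domain $H(m)$. Suppose that $\Lambda_\theta$ lies in the resolvent set of $A$ and that $\|(A-\lambda)^{-1}\|\le C/(1+|\lambda|)$ there. Then:

1. The symbols of $(A-\lambda)^{-1}$ are bounded in $S((m+|\lambda|)^{-1},g)$, uniformly in $\lambda\in\Lambda_\theta$.
2. For $f\in H_\infty(\Sigma_\theta)$ we have $f(A)=a_f^w$ with $\|a_f\|_l\le C_l\|f\|_\infty$ for all $l$. Moreover, $A^z$ has a symbol in $S(m^{\operatorname{Re}z},g)$ for every $z\in\mathbb C$.
3. Let $\mathcal S\hookrightarrow E\hookrightarrow\mathcal S'$ be a Banach space in which $\mathcal S$ is dense, and suppose that $b\mapsto b^w$ is continuous from $S(1,g)$ to $\mathcal L(E)$. Then $a^w$, with domain $\{u\in E:a^wu\in E\}$, has a bounded $H_\infty(\Sigma_\theta)$-calculus on $E$.

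Theorem C uses none of the four assumptions of [4] listed above. It applies even when $h\equiv1$, where there is no asymptotic calculus. In Section 6 we check that it contains the Weyl–Hörmander result of [4].

The last theorem shows that geodesic temperance is a real restriction, and that the form of Theorem B is optimal.

**Theorem D (examples).** Let $n\ge3$ and $0<\alpha<1$. There is a Hörmander metric $g=g^\sigma$ on $\mathbb R^{2n}$ and a scalar operator $S=p^w$, with $p\in S(1,g)$ and $\|S\|=1$, such that:

1. $g$ is not geodesically temperate.
2. $\|p^{\#k}\|_l\ge c\,e^{k^\alpha}$ for some $l$, some $c>0$, and all $k\geq 1$.
3. If $f\in C_c^\infty(-2,2)$ is not Gevrey of order $1/\alpha$, then $f(S+S^*)\notin\operatorname{Op}S(1,g)$.
4. There is no family of operators, continuous on $\mathcal S$ and on $\mathcal S'$, such that $\operatorname{Op}S(1,g)$ is the set of bounded operators whose iterated commutators with the family are all $L^2$-bounded.

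### Method

The main new step is Proposition 1. Temperance prevents a chain of nearby points $X_i$ from carrying the forms $g_{X_i}$ along a long, almost straight path in the space of positive definite forms. This yields a strict triangle inequality.

The passage from "no almost straight chains" to a power of a metric is an idea from the theory of snowflake metrics [17]. The analytic part uses a differential norm inequality, as in [9, 14, 15], and the confinement techniques of [7].

## 2. Standard facts

We use the following facts from [11, §§18.4–18.6] and [12, Chapter 2]. None requires geodesic temperance. The estimates depend on the metric and the weights only through their structure constants; see also [8].

**(S1)** The product $\#$ is continuous from $S(m_1,g)\times S(m_2,g)$ to $S(m_1m_2,g)$. The map $(a,b)\mapsto a\#b-ab$ is continuous into $S(m_1m_2h,g)$. Each $\partial_T$ is a derivation for $\#$. The operators $a^w$ act on $\mathcal S$ and $\mathcal S'$, and $a\mapsto a^wu\in\mathcal S$ is continuous for $u\in\mathcal S$.

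**(S2)** $\|a^w\|\le C\|a\|_l$ for some $l$.

**(S3)** There are points $X_j$ and a radius $r>0$ such that the balls $\{g_{X_j}(\cdot-X_j)<r^2\}$ have bounded overlap and support a nonnegative partition of unity $(\varphi_j)$ that is bounded in $S(1,g)$. Every weight $m$ is equivalent to a smooth weight belonging to $S(m,g)$, so no regularity of weights need be assumed.

**(S4)** Every positive definite form can be written as $\sum\lambda_j^{-1}(y_j^2+\eta_j^2)$ in suitable symplectic coordinates. For every affine symplectic map $\kappa$ there is a unitary $U$ with $(a\circ\kappa^{-1})^w=Ua^wU^*$.

We also need the geometry of the cone of positive definite forms [3, Chapters 4 and 6]. Given $P_0,P_1$, choose coordinates with $P_0=\sum v_r^2$ and $P_1=\sum e^{t_r}v_r^2$. Then
$$\delta(P_0,P_1)=\Big(\sum t_r^2\Big)^{1/2}$$
is a metric, and $P_1\le e^{\delta(P_0,P_1)}P_0$. The geodesic from $P_0$ to $P_1$ is $P_s=\sum e^{st_r}v_r^2$, $0\le s\le1$. Its midpoint, the geometric mean, is monotone in $P_0$ and $P_1$. Nonpositive curvature gives, for every $Q$,
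$$\delta(Q,P_s)^2\le(1-s)\,\delta(Q,P_0)^2+s\,\delta(Q,P_1)^2-s(1-s)\,\delta(P_0,P_1)^2.\tag{3}$$

## 3. A strict triangle inequality

Let $(G_X)_{X\in W}$ be positive definite forms satisfying
$$(G_X/G_Y)^{\pm1}\le C_0\big(1+G_X(X-Y)\big)^{N_0}.\tag{4}$$
Put
$$\ell(X,Y)=\log\big(e+G_X(X-Y)+G_Y(X-Y)\big)\ge1.$$

**Proposition 1.** There are constants $K\ge1$ and $\tau\in(0,1)$, depending only on $n,C_0,N_0$, and a symmetric function $\rho$ with $\rho\le\ell\le K\rho$, such that
$$\rho(X,Z)\le\max\{\rho(X,Y),\rho(Y,Z)\}+\tau\min\{\rho(X,Y),\rho(Y,Z)\}.\tag{5}$$

*Proof.* By (4) there is $C_1\ge1$ with
$$\delta(G_X,G_Y)\le C_1\log\big(e+G_X(X-Y)\big).\tag{6}$$
Put $\varepsilon=(4C_1)^{-2}$, and define $\beta\in(0,1)$ by $2^{1-\beta}=1+\varepsilon$. For a chain $X_0,\dots,X_k$ with $k\ge1$, write
$$G_i=G_{X_i},\quad L=\delta(G_0,G_k),\quad\lambda=\max_i\ell(X_{i-1},X_i),\quad J=\sum_{i=1}^k\ell(X_{i-1},X_i)^{1/\beta}.$$
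Since $J\ge k$, we have $\lambda+\log k\le(1+1/\beta)J^\beta$.

*Step 1. If every $G_i$ is within distance $D$ of the geodesic segment from $G_0$ to $G_k$, then*
$$L\le2C_1D+4C_1(\lambda+\log k).\tag{7}$$

Choose coordinates with $G_0=\sum v_r^2$ and $G_k=\sum e^{t_r}v_r^2$. The form $Q=\sum\min(1,e^{t_r})v_r^2$ lies below every form on the segment. Hence $Q\le e^DG_i$ for all $i$. The triangle inequality for $Q^{1/2}$ gives
$$Q(X_k-X_0)\le k^2e^{D+\lambda}.$$
Let $Z$ be the point whose $r$-th coordinate is that of $X_k$ if $t_r\ge0$, and that of $X_0$ otherwise. Then
$$G_0(Z-X_0)+G_k(Z-X_k)=Q(X_k-X_0).$$
By (6),
$$L\le\delta(G_0,G_Z)+\delta(G_k,G_Z)\le2C_1\log(e+k^2e^{D+\lambda}).$$
Since $\lambda\ge1$, this implies (7).

*Step 2. If $\delta(G_0,G_i)+\delta(G_i,G_k)\le(1+\varepsilon)L$ for all $i$, then $L\le8C_1(\lambda+\log k)$.*

We may assume $L>0$. Put $x=\delta(G_0,G_i)$ and $y=\delta(G_i,G_k)$. Apply (3) with $s=x/(x+y)$. The squared distance from $G_i$ to the segment is at most
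$$\frac{xy}{(x+y)^2}\big((x+y)^2-L^2\big)\le\frac{2\varepsilon+\varepsilon^2}{4}L^2\le\varepsilon L^2.$$
Thus (7) holds with $D=L/(4C_1)$, which proves the claim.

*Step 3. Every chain satisfies $L\le K_1J^\beta$, where $K_1=8C_1(1+1/\beta)$.*

We use induction on $k$. If the hypothesis of Step 2 holds, as it does for $k=1$, we are done. Otherwise it fails at some $0<i<k$. Split the chain at $X_i$, so that $J=J_1+J_2$. By induction and concavity,
$$(1+\varepsilon)L<K_1(J_1^\beta+J_2^\beta)\le K_12^{1-\beta}J^\beta=(1+\varepsilon)K_1J^\beta.$$

*Step 4. Construction of $\rho$.*

Step 3, applied to subchains, gives $\delta(G_i,G_j)\le K_1J^\beta$ for all $i,j$. Hence both $G_0(X_k-X_0)$ and $G_k(X_k-X_0)$ are at most $k^2\exp(K_1J^\beta+\lambda)$. It follows that $\ell(X_0,X_k)\le KJ^\beta$ for a suitable $K$.

Define $\rho(X,Y)=\inf J^\beta$, the infimum being over all chains from $X$ to $Y$ with $k\ge1$. Then $\rho\le\ell\le K\rho$, and $\rho^{1/\beta}$ satisfies the triangle inequality.

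For $x\ge y>0$ we have $(x+y)^\beta\le x^\beta+(2^\beta-1)y^\beta$, because $(x+y)^\beta-x^\beta$ decreases in $x$. This gives (5) with $\tau=2^\beta-1$. ∎

## 4. Proof of Theorem B

### 4.1. Symplectic metrics

Let $\gamma=\gamma^\sigma$ be a Hörmander metric. In this subsection all seminorms refer to $\gamma$. Since $G=\gamma$ satisfies (4), Proposition 1 provides a function $\rho$. By (4),
$$e^{\rho(X,Y)}\le C\big(1+\gamma_X(X-Y)\big)^{N_0+1}.\tag{8}$$
By (5) and (8), the functions $e^{\rho(\cdot,Y)}$ are weights, with structure constants independent of $Y$.

**Lemma 2.** Suppose that, for some $r>0$, the balls $\{\gamma_{X_j}(\cdot-X_j)<r^2\}$ have bounded overlap. Let $\kappa_j$ be affine maps with $\kappa_j(0)=X_j$ and $\gamma_{X_j}(\kappa_j(Z)-X_j)\asymp|Z|^2$, uniformly in $j$. Put $v_j=e^{\rho(\cdot,X_j)}$.

(a) The sum $\sum_jv_j^{-s_0}$ is bounded for some $s_0$.

(b) For each $s\ge0$, the map $b\mapsto b\circ\kappa_j^{-1}$ is continuous from $\mathcal S(W)$ to $S(v_j^{-s},\gamma)$, uniformly in $j$.

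(c) If $(b_j)$ is bounded in $\mathcal S(W)$, then $\sum_jb_j\circ\kappa_j^{-1}\in S(1,\gamma)$. Each seminorm of the sum is bounded by the supremum over $j$ of a Schwartz seminorm of $b_j$.

*Proof.* (a) Since $\det\gamma_X=1$, the balls all have the same volume. Fix $X$. If $1+\gamma_{X_j}(X-X_j)\le R$, then by (4) the $j$-th ball lies in $\{\gamma_X(\cdot-X)\le CR^{N_0+1}\}$. So there are at most $CR^{n(N_0+1)}$ such $j$. Sum over dyadic $R$ and use $\ell\le K\rho$.

(b) For every $M$,
$$|\partial_{T_1}\cdots\partial_{T_q}(b\circ\kappa_j^{-1})(X)|\le C_{M,q}(b)\,\big(1+\gamma_{X_j}(X-X_j)\big)^{-M}\prod_i\gamma_{X_j}(T_i)^{1/2},$$
where $C_{M,q}$ is a Schwartz seminorm. Replace $\gamma_{X_j}(T_i)$ by $\gamma_X(T_i)$ using (4), and apply (8).

(c) This follows from (a) and (b). ∎

Now take $X_j,\varphi_j$ from (S3). By (S4) we can choose affine symplectic maps $\kappa_j$ with $\kappa_j(0)=X_j$ and $\gamma_{X_j}(\kappa_j(Z)-X_j)=|Z|^2$. Let $U_j$ be the corresponding unitaries.

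The partial sums of $\sum\varphi_j$ are bounded in $S(1,\gamma)$ and converge to $1$ in $\mathcal S'$. Hence $\sum\varphi_j^w=I$ in the weak operator topology.

The next lemma is a variant of the factorization of confined symbols in [7] and [12, Theorem 2.3.15].

**Lemma 3.** There is a scalar $\vartheta\in\mathcal S(W)$ such that
$$\varphi_j^w=\Theta_jK_j\Theta_j,\qquad\text{where }\ \Theta_j=(\vartheta\circ\kappa_j^{-1})^w,\quad\|K_j\|\le1.$$

*Proof.* An operator has a Schwartz symbol exactly when its matrix in the Hermite basis $(\psi_\mu)$ is rapidly decreasing, and bounded sets correspond to bounded sets. The operators $F_j=(\varphi_j\circ\kappa_j)^w$ are self-adjoint, and their symbols are bounded in $\mathcal S(W)$. Therefore
$$t_\mu=\sup_{j,\nu}|\langle F_j\psi_\mu,\psi_\nu\rangle|^{1/4}$$
is rapidly decreasing, and $|\langle F_j\psi_\mu,\psi_\nu\rangle|\le t_\mu^2t_\nu^2$.

Define $\vartheta^w\psi_\mu=t_\mu\psi_\mu$. Then $F_j=\vartheta^w\tilde K_j\vartheta^w$, where the entries of $\tilde K_j$ are bounded by $t_\mu t_\nu$. Hence $\|\tilde K_j\|\le\sum t_\mu^2$. Multiply $\vartheta$ by a constant and conjugate by $U_j$. ∎

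For a bounded operator $A$ and $s\ge0$ put
$$\rho_{jk}=\rho(X_j,X_k),\qquad M_{jk}(A)=\|\Theta_jA\Theta_k\|,\qquad[A]_s=\sup_j\sum_ke^{s\rho_{jk}}M_{jk}(A).$$

**Lemma 4.** On $S(1,\gamma)$, the families of seminorms $([a^w]_s)_s$ and $(\|a\|_l)_l$ are equivalent.

*Proof.* By Lemma 2(b) and (S1), the symbol of $\Theta_ja^w\Theta_k$ is bounded in $S((v_jv_k)^{-s},\gamma)$ by seminorms of $a$, uniformly in $j,k$. Since $v_jv_k\ge e^{\rho_{jk}}$, (S2) gives
$$M_{jk}(a^w)\le C_s\|a\|_{l(s)}e^{-s\rho_{jk}}\qquad\text{for every }s.$$
By Lemma 2(a), each $[a^w]_s$ is therefore bounded by a seminorm of $a$.

Conversely, let $b_{jk}=(\varphi_j\#a\#\varphi_k)\circ\kappa_j$. By Lemma 3,
$$b_{jk}^w=\vartheta^w\,T_{jk}\,(\vartheta\circ\kappa_k^{-1}\circ\kappa_j)^w,\qquad\|T_{jk}\|\le M_{jk}(a^w).$$
By (4), the coefficients of the affine map $\kappa_k^{-1}\circ\kappa_j$ and of its inverse are bounded by $Ce^{C\rho_{jk}}$. So each Schwartz seminorm of $\vartheta\circ\kappa_k^{-1}\circ\kappa_j$ is at most $Ce^{s\rho_{jk}}$ for some $s$.

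If $P$ and $Q$ have kernels $k_P,k_Q\in\mathcal S$, then $PTQ$ has kernel
$$\int k_P(x,z)\,\big(Tk_Q(\cdot,y)\big)(z)\,dz.$$
Its Schwartz seminorms are bounded by $\|T\|$ times Schwartz seminorms of $k_P$ and $k_Q$. Thus each Schwartz seminorm of $b_{jk}$ is at most $Ce^{s\rho_{jk}}M_{jk}(a^w)$ for some $s$.

The same seminorm of $b_j=\sum_kb_{jk}$ is then at most $C[a^w]_s$. Since $a=\sum_jb_j\circ\kappa_j^{-1}$ in $\mathcal S'$, Lemma 2(c) finishes the proof. ∎

*Proof of (2) for $\gamma$.* Inserting $I=\sum_i\Theta_iK_i\Theta_i$ gives
$$M_{jk}(AB)\le\sum_iM_{ji}(A)M_{ik}(B).$$
By (5), $\rho_{jk}\le\rho_{ji}+\rho_{ik}$, and also
$$e^{s\rho_{jk}}\le e^{s\rho_{ji}}e^{\tau s\rho_{ik}}+e^{\tau s\rho_{ji}}e^{s\rho_{ik}}.$$
Hence
$$[AB]_s\le[A]_s[B]_s,\qquad[A^2]_s\le2[A]_s[A]_{\tau s}.\tag{9}$$

Let $\|A\|\le1$ and $\eta=(1+\tau)/2$. The bounds $M_{jk}(A)\le C$ and $M_{jk}(A)\le[A]_se^{-s\rho_{jk}}$ give
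$$M_{jk}(A)\le C[A]_s^\eta e^{-\eta s\rho_{jk}}.$$
If $(\eta-\tau)s\ge s_0$, Lemma 2(a) yields $[A]_{\tau s}\le C[A]_s^\eta$. With (9) we obtain, for some $C_2\ge1$,
$$[A^2]_s\le C_2[A]_s^{1+\eta}.$$

This applies to every power of $A$. So the numbers $y_i=\max\{1,C_2^{1/\eta}[A^{2^i}]_s\}$ satisfy $y_{i+1}\le y_i^{1+\eta}$. Write $k$ in binary and use the first inequality in (9):
$$[A^k]_s\le\prod_{2^i\le k}y_0^{(1+\eta)^i}\le y_0^{3k^\omega},\qquad\omega=\log_2(1+\eta)<1.$$
This holds for all large $s$, with the same $\omega$. Lemma 4 turns it into (2). ∎

### 4.2. General metrics

Let $\gamma_X$ be the geometric mean of $g_X$ and $g^\sigma_X$. In the coordinates of (S4),
$$g_X=\sum\lambda_j^{-1}(y_j^2+\eta_j^2),\qquad\gamma_X=\sum(y_j^2+\eta_j^2),\qquad g_X^\sigma=\sum\lambda_j(y_j^2+\eta_j^2),$$
with $\lambda_j\ge1$. Thus $g\le\gamma=\gamma^\sigma$.

It is known that $\gamma$ is a Hörmander metric and that $g$-weights are $\gamma$-weights ([16], [12, Proposition 2.2.20]). We recall the proof because we need uniform constants.

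Let $m$ be a $g$-weight, and let $C_0,N_0$ serve for both $g$ and $m$. Put $R=1+\gamma_X(Y-X)$. Split $Y-X=T'+T''$, where $T'$ consists of the components with $\lambda_j\ge C_0R$. Then
$$g_X(T')\le C_0^{-1},\qquad g_X^\sigma(T'')\le C_0R^2.$$
Use slow variation from $X$ to $X+T'$, and temperance from $X+T'$ to $Y$. This gives $(m(X)/m(Y))^{\pm1}\le CR^{2N_0}$.

In particular this bound holds for the weights $m_T(X)=g_X(T)^{1/2}$, uniformly in $T\ne0$. By duality and monotonicity of the geometric mean, $\gamma$ satisfies (4). For a symplectic metric, (4) gives both conditions in (1).

Now let $a\in S(1,g)\subset S(1,\gamma)$ with $\|a^w\|\le1$. By the Leibniz rule, $\partial_{T_1}\cdots\partial_{T_q}(a^{\#k})$ is a sum of $k^q$ terms of the form
$$a^{\#k_0}\#\,\partial_{I_1}a\,\#\,a^{\#k_1}\#\cdots\#\,\partial_{I_r}a\,\#\,a^{\#k_r}.$$
Here $I_1,\dots,I_r$ is a partition of $\{1,\dots,q\}$, $\partial_I=\prod_{i\in I}\partial_{T_i}$, and $0\le k_i\le k$.

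The $l$-th seminorm of $\partial_Ia$ in $S(\prod_{i\in I}m_{T_i},\gamma)$ is at most $\|a\|_{l+q;1,g}$. The powers of $a$ are estimated in $S(1,\gamma)$ by Section 4.1. Each term has at most $2q+1$ factors, so (S1) for $\gamma$ gives
$$|\partial_{T_1}\cdots\partial_{T_q}(a^{\#k})(X)|\le k^q\big(2+\|a\|_{l';1,g}\big)^{Ck^\omega}\prod_ig_X(T_i)^{1/2}.$$
Increasing $C$ absorbs the factor $k^q$. This proves (2).

Finally, let $A$ and $f$ be as in the last assertion of Theorem B. After a Gevrey cutoff and periodization, we can write on the spectrum of $A$
$$f(x)=\sum_{k\in\mathbb Z}f_ke^{ickx},\qquad|f_k|\le Ce^{-c'|k|^{1/s}}.$$
By (2), the exponential series for $e^{\pm icA}$ converge in $\operatorname{Op}S(1,g)$. These two operators are unitary, so (2) applies to their powers. Since $1/s>\omega$, the series $\sum f_ke^{ickA}$ converges in $\operatorname{Op}S(1,g)$. ∎

## 5. Proof of Theorem A

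*Part 1.* For $l'$ large, (S2) gives $\|a^w\|\le C_3R$ with $C_3\ge1$. Put
$$q=1-(C_3R)^{-2}a^*\#a,\qquad\epsilon=(2C_3^2R^4)^{-1}.$$
Then $0\le q^w\le1-\epsilon$. Apply (2) to $q/(1-\epsilon)$. For every $j$ we get
$$\|q^{\#k}\|_j\le\exp(-\epsilon k+B_jk^\omega),$$
where $B_j$ is controlled by a seminorm of $a/R$. Hence
$$b=(C_3R)^{-2}\sum_{k\ge0}q^{\#k}\#a^*$$
converges in $S(1,g)$, and $b^w=(a^w)^{-1}$. The quantitative bound follows from
$$\sum_ke^{-\epsilon k+Bk^\omega}\le\frac C\epsilon\,\sup_ke^{-\epsilon k/2+Bk^\omega}\le\exp\big(C_B\,\epsilon^{-\omega/(1-\omega)}\big).$$

For part 2 we need invertible symbols of every order. Their existence is due to Bony and Chemin [7]. We give a proof that provides the uniformity needed in Section 6.

**Lemma 5.** For every weight $m$ there are scalar symbols $e_m\in S(m,g)$ and $e_m'\in S(1/m,g)$ with $e_m\#e'_m=e'_m\#e_m=1$. Their seminorms are bounded in terms of the structure constants of $g$ and $m$.

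*Proof.* By (S3) we may assume $m\in S(m,g)$. For $|z|<1$ the symbols $m^z$ are uniformly bounded in $S(m^{\operatorname{Re}z},g)$, and they depend holomorphically on $z$ in $S(m+1/m,g)$. So $F(z)=m^z\#m^{-z}$ is bounded in $S(1,g)$, and each of its derivatives at a point $X$ is holomorphic in $z$.

Since $F(0)=1$, the Schwarz lemma gives $\|F(z)-1\|_l\le C_l|z|$. Choose an integer $N$ with $\|F(\pm1/N)^w-I\|\le1/2$. By part 1, both symbols $F(\pm1/N)$ have inverses in $S(1,g)$, with uniform bounds.

Thus $m^{1/N}$ has a left and a right inverse in $S(m^{-1/N},g)$, and these coincide. Take $e_m=(m^{1/N})^{\#N}$. ∎

*Part 2.* Every $b\in S(m,g)$ equals $(b\#e'_m)\#e_m$. Hence $e_m^w:H(m)\to L^2$ is bijective. Now apply part 1 to $e_{m_1}\#a\#e'_{mm_1}\in S(1,g)$. ∎

## 6. Proof of Theorem C

We may assume $m\in S(m,g)$. By the Neumann series, the resolvent hypothesis also holds on $\Lambda_{\theta'}$ for some $\theta'<\theta$.

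*Part 1.* By Theorem A, $(A-\lambda)^{-1}=r_\lambda^w$ with $r_\lambda\in S(1/m,g)$, for each $\lambda\in\Lambda_{\theta'}$. Put $t=|\lambda|$. The weights $m+t$ have structure constants independent of $t$. By Lemma 5, the symbols
$$(a-\lambda)\#e'_{m+t}$$
are therefore bounded in $S(1,g)$. The corresponding operators are invertible on $L^2$, with inverses $e_{m+t}^w(A-\lambda)^{-1}$.

To bound these inverses, write $e_{m+t}=p_t+tq_t$, where $q_t=e_{m+t}/(m+t)$ and $p_t=mq_t$. Then $q_t$ is bounded in $S(1,g)$ and $p_t$ is bounded in $S(m,g)$. Hence
$$\|e_{m+t}^w(A-\lambda)^{-1}\|\le\|(p_t\#r_0)^w\|\,\|A(A-\lambda)^{-1}\|+t\,\|q_t^w\|\,\|(A-\lambda)^{-1}\|\le C.$$
By the quantitative part of Theorem A, $e_{m+t}\#r_\lambda$ is bounded in $S(1,g)$. So
$$r_\lambda\ \text{ is bounded in }\ S\big((m+|\lambda|)^{-1},g\big),\qquad\lambda\in\Lambda_{\theta'}.\tag{10}$$
By the resolvent identity, $\lambda\mapsto r_\lambda$ is continuous with values in $S(1,g)$.

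*Parts 2 and 3.* Let $E$ be as in part 3, and let $A_E$ be the operator defined there. For $E=L^2$ it equals $A$, because $r_0\in S(1/m,g)$. The operator $A_E$ is closed and densely defined, and its resolvent is $r_\lambda^w$. By (10) it is invertible and sectorial.

Let $f$ be holomorphic on $\Sigma_\theta$ with $|f(\lambda)|\le|\lambda|^s$, where $|s|\le1/4$. For **every** $t>0$, the sectorial functional calculus [10, Chapter 2] gives
$$f(A_E)=(A_E+t)\,c_t^w,\qquad c_t=\frac i{2\pi}\int_{\partial\Sigma_{\theta'}}\frac{f(\lambda)}{\lambda+t}\,r_\lambda\,d\lambda.$$
The integral converges in $S(1,g)$. By Cauchy–Schwarz,
$$\int_0^\infty\frac{u^s\,du}{(u+t)(u+m(X))}\le C\,t^{s-1/2}m(X)^{-1/2}.$$
Together with (10), this shows that $t^{1/2-s}c_t$ is bounded in $S(m^{-1/2},g)$, uniformly in $t$ and $f$.

The symbol of $f(A_E)$ is $a_f=a\#c_t+tc_t$. By (S1),
$$|\partial_{T_1}\cdots\partial_{T_q}a_f(X)|\le C_q\,t^s\left[\Big(\frac{m(X)}t\Big)^{1/2}+\Big(\frac t{m(X)}\Big)^{1/2}\right]\prod_ig_X(T_i)^{1/2}.$$
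The left side does not depend on $t$. At each point $X$ we may therefore take $t=m(X)$. Thus $a_f$ is bounded in $S(m^s,g)$, uniformly in $f$.

For $s=0$ this gives $\|a_f\|_l\le C_l\|f\|_\infty$. It follows that $c_t^w$ maps $E$ into the domain of $A_E$, so $f(A_E)=a_f^w$ on all of $E$. Hence $\|f(A_E)\|_{\mathcal L(E)}\le C\|f\|_\infty$.

For complex powers, write $A^z=(A^{z/N})^N$ on $\mathcal S$, with $|\operatorname{Re}z|/N\le1/4$. ∎

The hypothesis of Theorem C can be checked on the symbol.

**Corollary 6.** Let $m\ge1$ and $a\in S(m,g)$, and assume that $h(X)\to0$ as $m(X)\to\infty$. Suppose that
$$|(a(X)-\lambda)^{-1}|\le C\,(m(X)+|\lambda|)^{-1}\qquad\text{for }X\in W,\ \lambda\in\Lambda_\theta,\ |\lambda|\ge R.$$
Then Theorem C applies to $a+c$ for all large $c>0$.

*Proof.* The pointwise inverses $b_\lambda=(a-\lambda)^{-1}$ are bounded in $S((m+|\lambda|)^{-1},g)$. By (S1),
$$(a-\lambda)\#b_\lambda-1=a\#b_\lambda-ab_\lambda$$
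is bounded in $S(hm/(m+|\lambda|),g)$. So it tends to $0$ in $S(1,g)$ as $|\lambda|\to\infty$. The same holds with the factors reversed.

By Theorem A, for large $\lambda\in\Lambda_\theta$ the symbol $a-\lambda$ has a $\#$-inverse, bounded in $S((m+|\lambda|)^{-1},g)$. Finally, $\lambda\in\Lambda_\theta$ implies $\lambda-c\in\Lambda_\theta$ and $|\lambda-c|\ge(|\lambda|+c)\sin(\theta/2)$. ∎

The hypoelliptic symbols of [4, §6] satisfy these assumptions with $m=1+|a|$. Indeed, the hypotheses there give the pointwise resolvent bound, the derivative bounds defining $S(m,g)$, and $m\le Ch^{-L}$. The derivative bounds make $m$ slowly varying, by Gronwall's lemma. It is temperate because $1\le m\le Ch^{-L}$, and because $g_X(X-Y)\ge C_0^{-1}$ implies $g_X^\sigma(X-Y)\ge C_0^{-1}h(X)^{-2}$.

## 7. Proof of Theorem D

We first prescribe norms along a curve in $\mathbb R^n$. We then extend them to all of $\mathbb R^n$ and lift them to phase space.

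### 7.1. The curve

Choose $B>1$ so large that
$$\frac1{B^\alpha-1}+\frac6{B^{1-\alpha}-1}\le\frac12.$$
For $i=1,2,3$ let $\zeta_i(t)=\max\{0,1-6\operatorname{dist}(t-i/3,\mathbb Z)\}$. These functions are $1$-periodic and $6$-Lipschitz, and at most one of them is nonzero at each point. Put
$$u_i(t)=\sum_{j\ge0}B^{j\alpha}\big(\zeta_i(t/B^j)-\zeta_i(0)\big)\quad(i\le3),\qquad u_i=0\quad(3<i\le n).$$
Then $u_i(0)=0$ and
$$|u_i(t)-u_i(s)|\le\sum_jB^{j\alpha}\min\{1,6|t-s|B^{-j}\}\le C|t-s|^\alpha.\tag{11}$$

**Claim.** If $t-s\ge1$, there are $i\le3$ and $r\in[s,t]$ with
$$u_i(r)\ge\max\{u_i(s),u_i(t)\}+c(t-s)^\alpha,\qquad c=\tfrac12B^{-\alpha}.\tag{12}$$

Choose $j$ with $B^j\le t-s<B^{j+1}$. Since there are three functions and two endpoints, there is an $i$ with $\zeta_i(s/B^j)=\zeta_i(t/B^j)=0$. Let $r_0\in\{s,t\}$ be an endpoint at which $u_i$ is largest. There is $r\in[s,t]$ with $|r-r_0|\le B^j$ and $\zeta_i(r/B^j)=1$. Then
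$$u_i(r)-u_i(r_0)\ge B^{j\alpha}-\sum_{k<j}B^{k\alpha}-6\sum_{k>j}B^{k\alpha}B^{j-k}\ge\tfrac12B^{j\alpha}.$$
This proves the claim.

Define a curve $x(t)$ in $\mathbb R^n$, norms $|\cdot|_t$, and functions $D_t$ by
$$x_i(t)=\int_0^te^{u_i(r)}dr,\qquad|v|_t^2=\sum_ie^{-2u_i(t)}v_i^2,\qquad D_t(y)=1+|y-x(t)|_t.$$
With $i$ and $r$ as in (12), integrate over a unit subinterval of $[s,t]$ containing $r$. By (11), $x_i(t)-x_i(s)\ge c_1e^{u_i(r)}$ for some $c_1>0$. So (12) gives, for all $y\in\mathbb R^n$ and $|t-s|\ge1$,
$$|y-x(s)|_s+|y-x(t)|_t\ge c_1e^{c|t-s|^\alpha}.\tag{13}$$
By (11) and (13), there is $N\ge1$ such that
$$e^{|u_i(s)-u_i(t)|}\le C\big(D_s(y)D_t(y)\big)^N\qquad(s,t\in\mathbb Z,\ y\in\mathbb R^n,\ i\le n).\tag{14}$$

### 7.2. The metric

In the spirit of McShane's extension formula, put
$$w_i(y)=\min_{t\in\mathbb Z}e^{-u_i(t)}D_t(y)^{3N},\qquad Q_y(v)=\sum_iw_i(y)^2v_i^2.$$
By (14), the $t$-th term is at least $C^{-1}D_t(y)^{2N}D_0(y)^{-N}$. By (13) this tends to infinity with $|t|$, locally uniformly in $y$. So the minimum exists, and $w_i$ is positive and continuous. Taking $y=x(k)$ in (14) shows that
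$$w_i(x(k))\asymp e^{-u_i(k)},\qquad k\in\mathbb Z.\tag{15}$$

Fix $y$ and $i$, and let $t$ attain the minimum defining $w_i(y)$. Abbreviate $D_s=D_s(y)$. For every $s\in\mathbb Z$, minimality and (14) give
$$D_t^{3N}\le C(D_sD_t)^ND_s^{3N},$$
that is, $D_t\le CD_s^2$. Using (14) again, for every index $j$,
$$e^{-u_j(t)}\le C(D_sD_t)^Ne^{-u_j(s)}\le Ce^{-u_j(s)}D_s^{3N}.$$
Minimizing over $s$ gives $|v|_t^2\le CQ_y(v)$. Hence, for all $z$,
$$w_i(z)\le e^{-u_i(t)}D_t(z)^{3N}\le w_i(y)\big(1+|y-z|_t\big)^{3N}\le Cw_i(y)\big(1+Q_y(y-z)\big)^{3N/2}.$$

In particular $1+Q_z(y-z)\le C(1+Q_y(y-z))^{3N+1}$. Exchanging $y$ and $z$, we conclude that for some $N'$
$$\big(w_i(y)/w_i(z)\big)^{\pm1}\le C\big(1+Q_y(y-z)\big)^{N'}.\tag{16}$$
Therefore
$$g_{(y,\eta)}=\sum_i\big(w_i(y)^2dy_i^2+w_i(y)^{-2}d\eta_i^2\big)$$
satisfies $g=g^\sigma$ and (4). It is a Hörmander metric.

*Proof of part 1.* Let $X_t=(x(t),0)$. For $k\in\mathbb Z$ and $|t-k|\le1$, (11) gives $|x'(t)|_k\le C$ and $|x(t)-x(k)|_k\le C$. By (15) and (16), the curve $t\mapsto X_t$ has bounded $g$-speed. So $d(X_0,X_k)\le C|k|$.

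Geodesic temperance, together with (15) and (11), would now imply $|u_i(t)|\le C\log(2+|t|)$ for all $i$ and $t$. This contradicts (12) on long intervals $[0,t]$. ∎

### 7.3. The shift operator

Let $L_k=\operatorname{diag}(e^{u_i(k)})$. Choose $\chi\in C_c^\infty(\{|y|<c_1/2\})$ with $\|\chi\|_{L^2}=1$, and put
$$\chi_k(y)=(\det L_k)^{-1/2}\chi\big(L_k^{-1}(y-x(k))\big),\qquad k\in\mathbb Z.$$
By (13) the supports are disjoint, so $(\chi_k)$ is orthonormal. Define
$$Su=\sum_{k\in\mathbb Z}\langle u,\chi_k\rangle\chi_{k+1}.$$
Clearly $\|S\|=1$.

To see that $S\in\operatorname{Op}S(1,g)$, let $\kappa_k(y,\eta)=(x(k)+L_ky,\,L_k^{-1}\eta)$. The corresponding unitary $U_k$ is the dilation and translation taking $\chi$ to $\chi_k$. By (11), the functions $U_k^*\chi_{k+1}$ form a bounded set in $C_c^\infty$. So the $k$-th summand of $S$ has symbol $b_k\circ\kappa_k^{-1}$, with $(b_k)$ bounded in $\mathcal S(W)$.

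By (13) and (15), the points $X_k$ and the maps $\kappa_k$ satisfy the hypotheses of Lemma 2. Hence $S=p^w$ with $p\in S(1,g)$.

By (13) with $s=0$, we have $1+|y|\gtrsim e^{c|k|^\alpha}$ on the support of $\chi_k$. The map $b\mapsto b^w\chi_0$ is continuous from $S(1,g)$ to $\mathcal S$. So there are $l$ and $C$ with
$$|\langle b^w\chi_0,\chi_k\rangle|\le C\|b\|_l\,e^{-|k|^\alpha}\qquad\text{for all }b\in S(1,g),\ k\in\mathbb Z.\tag{17}$$

*Proof of part 2.* Combine (17) with $\langle S^k\chi_0,\chi_k\rangle=1$. ∎

*Proof of part 3.* The closed span of the $\chi_k$ reduces $S$, and on it $S$ is the bilateral shift. So $\langle f(S+S^*)\chi_0,\chi_k\rangle$ is the $k$-th Fourier coefficient of $t\mapsto f(2\cos t)$.

If $f(S+S^*)\in\operatorname{Op}S(1,g)$, then by (17) these coefficients are $O(e^{-|k|^\alpha})$. Thus $f(2\cos t)$ is Gevrey of order $1/\alpha$, and so is $f$ on $(-2,2)$. ∎

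*Proof of part 4.* Let $T=\sum_{k\ge1}e^{-k^{\alpha/2}}S^k$. By (17), $T\notin\operatorname{Op}S(1,g)$.

Suppose that all iterated commutators of $S$ with a given family are bounded. By the Leibniz rule and $\|S\|=1$, each commutator of order $q$ applied to $S^k$ has norm $O(k^q)$. So all iterated commutators of $T$ with that family are bounded as well. The family therefore cannot characterize $\operatorname{Op}S(1,g)$. ∎

Part 4 does not conflict with the criterion of [7, Theorem 5.5]. That criterion concerns localized operators and requires bounds that are uniform over all localizations.

On $L^2$ alone, boundedness of the $H_\infty$-calculus can also be approached through the Hilbert space criteria of [1]. Those criteria do not give the symbol estimates of Theorem C or its conclusion on other spaces $E$.
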